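# The Onset of Chaos in the One-Dimensional Plasma with Periodic Boundary Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact energy at which the periodic one-dimensional sheet plasma becomes chaotic. In natural units, sheets can cross once the total energy exceeds $1/4$, yet the Lyapunov exponents vanish up to $E=1/3$, for any number $N\ge3$ of sheets. Just above this energy the largest exponent is positive on a set of positive Liouville measure. For $N\ge4$ this remains true up to energies of order $N^3$. For three sheets we derive the onset law of the mean exponent, including its constant. The proof reduces the motion to a strongly sheared map with grazing singularities and extends to it a method recently developed for the standard map. No numerical input is used.

## I. INTRODUCTION

Parallel charged sheets in a neutralizing background form one of the simplest systems with long-range forces. The model goes back to Dawson [2]. It is equivalent to the "ding-dong" chain of colliding oscillators [3,4].

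Kumar and Miller [1] computed the largest Lyapunov exponent of the periodic version for four and forty sheets. They found that it is zero in the absence of crossings and rises as crossings set in. They later computed full spectra [5]. For three sheets, their Poincaré plots [6] suggested that the motion stays integrable over a short range of energies after crossings begin. Roy and Pikovsky [7] observed chaotic three-particle breathers in the ding-dong chain. All this evidence is numerical. To our knowledge, no exact threshold was known, nor any proof of chaos on a set of positive measure.

Take the sheet mass, the mean spacing and the plasma frequency as units. Let $E$ be the total energy in the center-of-mass frame, measured from its minimum. "Measure" means Liouville measure on the energy surface.

**Theorem.**

(a) *For $N\ge3$ and $E\le1/3$, all Lyapunov exponents vanish almost everywhere.*

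(b) *For $N=3$ put $\varepsilon=\sqrt{6E-2}$. As $E\downarrow1/3$, the microcanonical mean of the largest exponent satisfies*
$$\langle\lambda\rangle=\frac{12+o(1)}{\sqrt5\,\pi\,(2\pi+3\sqrt3)}\;\varepsilon^3\ln\frac1\varepsilon .\tag{1}$$
*In particular, $\lambda>0$ on a set of positive measure for every sufficiently small $\varepsilon>0$.*

(c) *Let $N\ge4$, let $1\le p\le N/4$ be an integer, and let*
$$\frac p3<E<\frac p3+\frac{(N-2p)^3}{72\pi^2}.$$
*Then at least $p$ exponents are positive on a set of positive measure.*

The obstacle is that folds can exchange expanding and contracting directions and so cancel earlier growth. For the standard map this obstacle was overcome only recently, by OpenAI [8], with an effective version by Slijepčević [9]. Their theorems concern that smooth map and do not apply here. We take two ideas from them:

- Deep cancellations are rare. This is shown by matching expansion scales on the two sides of a point and nesting the resulting exclusions, in the spirit of [10].
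- A stretch of fast growth makes its past and future nearly independent.

We prove the versions we need. The other ingredients are the reduction to a return map, its algebraic nondegeneracy, the control of its singularities, and a short induction that replaces the balance across scales in [8,9].

Section II proves (a) and constructs the return map. Section III computes its mean exponent. Section IV deduces (b) and (c), and Sec. V discusses the results. Throughout, $C$ denotes constants independent of $\varepsilon$, and $o(1)$ refers to $\varepsilon\to0$.

## II. THE ONE-DIMENSIONAL PLASMA

### A. Equations of Motion and Complex Amplitudes

Label the sheets by their order on the ring, and let $y_j$ be the displacement of sheet $j$ from equilibrium. Between crossings $\ddot y_j=-y_j$ [1]. A crossing occurs when $y_j-y_{j+1}=1$. After relabeling it becomes an exchange of velocities, which we call a collision. Relabeling does not affect the exponents.

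The amplitudes $z_j=(y_j+i\dot y_j)e^{it}$ are constant between collisions, and $E=\frac12\sum|z_j|^2$. Put $w_j=z_j-z_{j+1}$, and call bond $j$ *active* if $|w_j|>1$. An active bond collides when $w_je^{-it}=1+i\sqrt{|w_j|^2-1}$. The collision acts by
$$w_j\mapsto w_je^{-2i\varphi},\qquad \varphi=\arctan\sqrt{|w_j|^2-1},\tag{2}$$
and preserves $z_j+z_{j+1}$ and the other amplitudes.

The internal energy of a pair is $|w_j|^2/4$, so crossings begin at $E=1/4$. The internal energy of sheets $1,2,3$ is
$$Q=\tfrac13\left(|w_1|^2+|w_2|^2+\operatorname{Re}w_1\bar w_2\right)\ge\tfrac13|w_1||w_2|.$$
Two adjacent active bonds therefore require $E>1/3$, and two disjoint ones require $E>1/2$.

For $E\le1/3$ at most one bond is active. By (2) its modulus is conserved, so it remains the only active bond. After $n$ collisions $w_j$ has rotated through $2n\varphi(|w_j|)$, and the derivative of the flow is $O(n)$. This proves (a).

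### B. The Return Map

We treat two systems together: the ring with $N=3$, and a *triple* of consecutive sheets whose outer bonds never collide. Let $Q=1/3+\varepsilon^2/6$ and $M=1/\varepsilon$.

The combination $\zeta=w_1+2w_2$ is unchanged by collisions of bond 1, and $Q=|w_1|^2/4+|\zeta|^2/12$. Modulo the common phase, use the coordinates $(A,\psi)$ defined by
$$|w_1|^2=1+\varepsilon^2A,\qquad \arg(-\zeta/w_1)=2\varepsilon\psi .$$
The invariant area is proportional to $dA\,d\psi$. For the triple, $\psi$ has period $\ell=\pi M$. For the ring, the symmetry $w_2\leftrightarrow w_3$ reverses $\zeta$, and we divide by it, so that $\ell=\pi M/2$.

Write $|w_2|^2=1+\varepsilon^2B$. Then $B$ decreases in $|\psi|$ for $|\psi|\le\ell/2$. On bounded complex sets, $B=1-A-\psi^2+O(\varepsilon^2)$. A collision of bond 1 is the twist
$$\Gamma(A,\psi)=(A,\psi+a(A)),\qquad a(A)=M\arctan(\varepsilon\sqrt A).$$
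The symmetry $w_1\leftrightarrow w_2$ is an analytic area-preserving involution $\sigma(A,\psi)=(B,-\psi+O(\varepsilon^2))$.

Both bonds are active in the lens $D=\{A>0,\ B>0\}$. There $w_2=-w_1+O(\varepsilon)$, so the two bonds collide alternately and the third bond of the ring is inactive. Always call "bond 1" the one that has just collided. Successive states are then related by $\Gamma\sigma$ inside $D$ and by $\Gamma$ outside it.

Define the entry and exit sets
$$\mathcal X=\{x\in D:\Gamma^{-1}x\notin D\},\qquad \mathcal Y=\{y\in D:\Gamma y\notin D\}.$$
The *passage* $S:\mathcal X\to\mathcal Y$ is $Sx=\sigma(\Gamma\sigma)^{k-1}x$, with the least $k\ge1$ giving a point of $\mathcal Y$. The *return* $L:\mathcal Y\to\mathcal X$ is the first return of $\Gamma$ to $D$. Both are defined almost everywhere, by recurrence.

Writing $S=(F,\Psi)$, the map $T=LS$ is
$$T=\big(F,\ \Psi+m\,a(F)-q\ell\big),\qquad DT=DS+m\,a'(F)\,\partial_\psi\otimes dF.\tag{3}$$
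Here $m$ counts the collisions of the return and $q\ge1$ counts its turns. We have $m\,a'(F)\ge M/C$. The successive triples $(k,m,q)$ form the *itinerary* of an orbit.

The reflection $\iota(A,\psi)=(A,-\psi)$ commutes with $\sigma$ and reverses $\Gamma$. Hence $x^*=\iota Sx$ is an involution of $\mathcal X$ that preserves area and reverses orientation, and
$$T^l(x^*)=(T^{-l}x)^*.\tag{4}$$

### C. The Limiting Passage

At $\varepsilon=0$ put $u_0=\sqrt A$, $r=\sqrt{1-A}$ and $\psi_0=\psi$. The entry set is
$$\mathcal X_0=\{0<A<1,\ -r<\psi<\min(r,u_0-r)\},\qquad|\mathcal X_0|=\frac4{3\sqrt5}.$$
The passage is given by
$$u_{i+1}^2=1-u_i^2-\psi_i^2,\qquad\psi_{i+1}=u_{i+1}-\psi_i .\tag{5}$$
It ends at the first $k\ge1$ with $u_{k+1}^2\le0$, and $F=u_k^2$. Call it *simple* if $k=1$.

**Lemma 1.** *For any complex $A$ and any $k\ge1$, no determination of the algebraic function $\psi_0\mapsto u_k^2$ is constant.*

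*Proof.* Continue to $\psi_0\to\infty$. We claim that $u_j/\psi_0$ has a nonzero limit and that $z_j=\lim\psi_j/u_j$ has real part at least $1/2$. This holds for $j=1$, where $z_1=1\pm i$. By (5),
$$\frac{u_{j+1}^2}{u_j^2}\to-(1+z_j^2)\ne0,\qquad z_{j+1}=1\pm\frac{iz_j}{\sqrt{1+z_j^2}}.$$
If $\operatorname{Re}z\ge\frac12$, then $\mu=|1+z^2|$ satisfies $\mu^2=(1-|z|^2)^2+4(\operatorname{Re}z)^2\ge1$. Therefore
$$\Big(\operatorname{Im}\frac z{\sqrt{1+z^2}}\Big)^2=\frac{1-(\mu-|z|^2)^2}{4\mu^2}\le\frac14,$$
which closes the induction. ∎

Put $f=F_A/F_\psi$ and $\mathcal W=4f'''f^{(5)}-5(f^{(4)})^2$, with derivatives taken in $\psi$. Note that $\mathcal W=0$ whenever $f'''$ has the form $\mathrm{const}/(\psi-\psi')^4$.

**Lemma 2.**

(i) *On simple passages, $f=1/(2\psi)$ and $\psi<0$.*

(ii) *On the other passages, $\mathcal W\ne0$ almost everywhere.*

(iii) *Every level $A\in(0,1)$ contains a point of $\mathcal X_0$ whose passage is finite, with $u_{k+1}^2<0$ and $F_\psi\neq0$.*

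*Proof.* (i) Here $F=1-A-\psi^2$. If $\psi\ge0$, the entry condition gives $u_0>r\ge u_1$. Then $u_2^2=u_0^2-u_1^2+2\psi u_1>0$, so the passage is not simple.

(ii) Write $F=\tilde F(B,\psi_1)$, where $B=u_1^2$ and $\tilde F$ involves $k-1$ steps. Continue $F$ analytically to a generic point of $B=0$. By Lemma 1 on the level $0$, every determination of $\tilde F$ is holomorphic there and has $\tilde F_{\psi}\ne0$.

With $Y=\tilde F_B+\tilde F_\psi/(2u_1)$ we have $F_A=-Y$ and $F_\psi=-2\psi Y-\tilde F_\psi$. Hence
$$1/f=2\psi+2u_1+O(u_1^2).$$
At fixed $A$, the function $f$ thus has a square-root branch point $\psi'$, and $f'''\sim\mathrm{const}\,(\psi-\psi')^{-5/2}$ with a nonzero constant. So $\mathcal W\not\equiv0$ on every determination.

(iii) We give a suitable $\psi$ in three ranges.

- For $A<1/2$, take $\psi=-\sqrt{1-2A}$. Then $u_1=u_0$.
- For $1/2\le A\le0.7$, put $\psi=-r\cos\vartheta$. Then $u_2^2-u_1^2=1-r^2(2-\cos2\vartheta+\sin2\vartheta)$ changes sign on $(0,3\pi/8)$. At a zero, $u_2=u_1$, $\psi_2=\psi$ and $u_3=u_0$.
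- For $A>0.7$, take $\psi=r/\sqrt5$. Then $\psi_1=\psi$ and $u_2=u_0$.

Each point lies in $\mathcal X_0$. With $k=1,3,2$ respectively, $u_{k+1}^2=r^2-(u_0-\psi)^2<0$. These inequalities persist when $\psi$ is varied slightly, and Lemma 1 supplies a nearby value with $F_\psi\neq0$. ∎

Call a point of $\mathcal X_0$ *regular* if its passage is finite, $u_{k+1}^2<0$, $F_\psi\ne0$, and either $k=1$ or $\mathcal W\ne0$. Almost every point is regular. Near a compact set of regular points, $S$ converges holomorphically to its limit $S_0$.

The point $x^\circ=(1/4,-1/\sqrt2)$ is simple and has $A=B=1/4$. Near it, $(A,B)$ are coordinates, $F=B$, and $x\mapsto x^*$ exchanges $A$ and $B$. Let $G=G^*$ be the square $|A-\frac14|,|B-\frac14|<\rho_0$ about $x^\circ$, where $\rho_0$ is a small absolute constant.

On the levels meeting $G$, the step $a(A)$ is shorter than the chord of $D$. So $q=1$ there, and a perturbed return is valid whenever its endpoints lie in $\mathcal Y$ and $\mathcal X$.

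## III. STABILITY AND CHAOS

The goal of this section is the following.

**Proposition.** *The mean over $\mathcal X$ of the largest Lyapunov exponent of $T$ is $(1+o(1))\ln M$.*

### A. Growth and Singularities

Let $\Pr$ be normalized area on $\mathcal X$, and put
$$x_i=T^ix,\qquad J_{a,b}=DT^{b-a}(x_a),\qquad g(a,b)=\log_M\|J_{a,b}\|.$$
The determinants are 1, so $g$ is symmetric and nonnegative and obeys the triangle inequality.

Let $\hat s_{a,b}$ be the unit vector most contracted by $J_{a,b}$. Applying the matrices to these vectors gives
$$\|J_{a,b}\|\ge\|J_{i,a}\|\,\|J_{i,b}\|\,|\hat s_{i,a}\wedge\hat s_{i,b}|,\tag{6}$$
$$|\hat s_{0,l}\wedge\hat s_{0,l+1}|\le\frac{\|J_{l,l+1}\|}{\|J_{0,l}\|\,\|J_{0,l+1}\|}.\tag{7}$$

For fixed $n$, the points $x_{-n},\dots,x_n$ lie in a fixed compact regular set with probability as close to 1 as we wish. Equation (3) then shows that, in probability,
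$$\liminf_{\varepsilon\to0}g(0,\pm n)\ge n,\qquad \log_M|\hat s_{0,1}\wedge\hat s_{0,-1}|\to0 .\tag{8}$$
Indeed, $\hat s_{0,1}$ approaches $\ker dF$ and $\hat s_{0,-1}$ approaches $\partial_\psi$.

**Lemma 3.** *There is a function $W(x)=W(x^*)\ge0$, with mean bounded uniformly in $\varepsilon$, such that the cost $c=W/\ln M$ has the following properties.*

(i) *On the complex ball of radius $M^{-c}$ about $x$, the branches followed by $x$ are holomorphic. The first and second derivatives of $S$ and of $x\mapsto x^*$ are at most $M^c$. Those of $T$ and of $x\mapsto T(x^*)$ are at most $M^{1+c}$.*

(ii) *Real points of this ball lie in $\mathcal X$ and have the same passage as $x$. The returns leaving $Sx$ and arriving at $x$ have $q\le e^W$. They keep their integers $m,q$ when both endpoints move by less than $M^{-c}$.*

*Proof.* Put
$$W_0(x)=\sum_{i<k}\big(1+|\ln A|+|\ln B|\big)\big((\Gamma\sigma)^ix\big)+\sum_{0<i\le m}\ln^+\frac1{|B(\Gamma^iSx)|}+\ln^+(\varepsilon m),$$
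and take $W=C\,(W_0(x)+W_0(x^*))$ with $C$ large.

Each collision is holomorphic within a constant multiple of its distance to grazing, with derivatives bounded by a power of that distance. The chain rule gives (i). Along a return, the displacement of $\psi$ is linear in the number of steps, so it is bounded by its values at the two ends. This gives (ii).

As $x$ ranges over $\mathcal X$, the points in the first sum fill disjoint subsets of $D$. Those in the second sum fill disjoint subsets of an annulus of area $O(M)$. The logarithms are uniformly integrable over these sets, and $\int m=O(M)$. Hence the mean of $W$ is bounded. ∎

Write $c_i=c(x_i)$. Then $g(i,i+1)\le1+c_i$, and the mean of $c_i$ tends to zero. By (4), forward growth from $x^*$ equals backward growth from $x$, up to the costs at the two ends.

Fix $\eta=10^{-3}$. Consider a forward orbit whose first map is either $T$ or $x\mapsto T(x^*)$, and whose later maps are $T$. Let $t_l$ be the images of a unit vector $e$. Call $j\ge1$ a *hyperbolic time* if
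$$\sum_{l\le i<j}c_i\le\eta(j-l),\qquad|t_l|\le M^{-(1-\eta)(j-l)}|t_j|\qquad(0\le l<j).$$

**Lemma 4.** *Let $j$ be hyperbolic, $l<j$, and $s$ complex with $|s|\le r_l:=M^{0.8(j-l)}/|t_j|$. Then the orbit $x_n(s)$ of $x+se$ under the branches of $x$ exists for $n\le l+1$, and*
$$|x_n(s)-x_n-st_n|\le M^{-0.1}|s||t_n|.$$

*Proof.* Use induction on $n$. The displacement at a step $i<n$ is at most $2|s||t_i|\le2M^{-(0.2-\eta)(j-i)}$, so Lemma 3 applies. The quadratic remainders, propagated linearly, total at most
$$C\sum_{i<n}M^{n-i+\eta(j-i)}|s|^2|t_i|^2.$$
Since $|t_n|\ge M^{-(1+\eta)(j-n)}|t_j|$, this is at most $C|s||t_n|\sum_{i<n}M^{-(0.2-4\eta)(j-i)}$. ∎

Suppose now that $s$ is real and $|st_j|$ is below a small constant. By Lemma 3(ii), these branch orbits are true orbits with the itinerary of $x$, provided that $W(x_j)$ is bounded or $x_j\in G$.

### B. Random Phases

**Lemma 5.** *There is $\kappa_0>0$ with the following property. Given $\gamma>0$, there is $n_0$ such that, for all small $\varepsilon$, at least $4\kappa_0n_0$ of the points $x_1,\dots,x_{n_0}$ lie in $G$ with probability greater than $1-\gamma$.*

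*Proof.* The return depends on the fast phase $\omega=\ell/a(F)\bmod1$. In the limit it sends $(A,\psi)$ to $L_\omega(A,\psi)$, defined as the point of the entry chord at level $A$ that lies in $\psi-q\omega\sqrt A+\sqrt A\,\mathbb Z$, with the least $q\ge1$. Define the Markov operator
$$\Pi\phi(x)=\int_0^1\phi(L_\omega S_0x)\,d\omega .$$

Call every level $0$-admissible. Call a level $j$-admissible if almost all its points are regular and have $(j-1)$-admissible exit level. Since $S_0$ preserves area, almost every level is $j$-admissible for all $j$.

Let $\phi$ be bounded and continuous. We claim that if curves converge in $C^1$ to a horizontal segment on a $j$-admissible level, then the averages of $\phi\circ T^j$ over them converge to the average of $\Pi^j\phi$ over the segment.

To prove this by induction, discard a small part of the segment, leaving a compact regular set. Cut the curves into arcs on which $\omega$ advances by one. Because $F_\psi\neq0$, these arcs have length $O(\varepsilon)$ and $\omega$ is asymptotically affine on them. The image of the arc at $x$ consists of pieces converging in $C^1$ to the horizontal segments $\omega\mapsto L_\omega S_0x$. The induction hypothesis applies to these pieces, and dominated convergence proves the claim.

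Consequently $\Pi$ preserves area, and the mean of $\phi(x_0)\phi(x_j)$ converges to that of $\phi\,\Pi^j\phi$.

Next, $\Pi$ is ergodic. A bounded invariant function satisfies $\phi(L_\omega S_0x)=\phi(x)$ almost everywhere. The term $q=1$ sweeps the whole entry chord, so $\phi$ depends only on $A$, and $\phi(A)=\phi(F(A,\psi))$. Near the points of Lemma 2(iii), $(A,F)$ are coordinates. Hence $\phi$ is almost everywhere constant near each level, and therefore constant.

Take a continuous $\phi$ with $0\le\phi\le1_G$ and limiting mean $5\kappa_0>0$. The mean ergodic theorem and Chebyshev's inequality finish the proof. ∎

### C. Cancellations

Fix a compact regular set $K$ containing a neighborhood of $G$, and a number $\bar W$. Call $x$ *tame* if $x,x^*\in K$ and $W(x)\le\bar W$. Let $X_n$ be the set of points with these three properties:

- Some unit vector $v$ has $|J_{0,\pm n}v|\le M^{-(1-\theta)n}$.
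- $\sum_{|i|\le n}c_i\le\theta n$, and at most $\theta n$ of the points $x_i$ with $|i|\le n$ are not tame.
- At least $\kappa_0n$ of the points $x_i$ with $1\le i\le n/2$ lie in $G$.

**Lemma 6.** *There are $\theta>0$ and $C$, depending only on $\kappa_0$, such that for every $K$ and $\bar W$, and all small $\varepsilon$, $\Pr(X_n)\le C2^{-n}$ for all $n$.*

*Proof.* We may assume that $n$ is large. One coordinate vector $e$ has $|e\wedge v|\ge1/\sqrt2$. Let $e'$ be the other, and rescale so that $v=e'-R_ve$. By Fubini's theorem it suffices to work on a line $x+se$.

Follow $e$ and $v$ along the forward orbit of $x$ (the plus side) and of $x^*$ (the minus side). On each side the images satisfy $|t_l\wedge v_l|=1$.

*Step 1: matched times.* Call $j<n$ *good* on a side if it is hyperbolic, the point at time $j$ is tame, and $|v_{j+1}|\le M^{-(1-\eta)}|v_j|$.

The quantities
$$1+2c_l-\log_M\frac{|t_{l+1}|}{|t_l|}\ \ (\ge c_l),\qquad 1+c_l+\log_M\frac{|v_{l+1}|}{|v_l|}\ \ (\ge0)$$
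have sums at most $C\theta n+C$. By the lemma of Pliss [11], all but $C\theta n+C$ times are good.

Put $\tau_l^\pm=\log_M|t_l^\pm|$. For each good plus time $j\le n/2$ with $x_j\in G$, take the first $l$ with $\tau_l^-\ge\tau_j^+$. The values $\tau_j^+$ are $(1-\eta)$-separated, so a given $l$ is selected at most $3+2c(x_{1-l})$ times. With at most $C\theta n+C$ exceptions, both $l-1$ and $l$ are therefore good. One of them, $j'$, has $|\tau^-_{j'}-\tau^+_j|\le0.6$.

Choose $\theta$ small and keep every third pair. We obtain $\lfloor\kappa_0n/6\rfloor$ *matched pairs* $(j,j')$, increasing in both entries. The quantity $P=\max(|t_j^+|,|t_{j'}^-|)$ grows by a factor of at least $M$ from each pair to the next. There are at most $4^n$ possible patterns of pairs.

*Step 2: the slope of $v$.* For a covector $\xi$ at time $j$, define its slope $R[\xi]=\xi(t_j')/\xi(t_j)$, where $t'_j$ is the image of $e'$. Thus $\xi(v_j)=\xi(t_j)(R[\xi]-R_v)$.

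By (3), $\psi/a(A)$ at time $j+1$ equals $m+(\Psi-q\ell)/a(F)$. Its differential is a multiple, of order $M$, of
$$\xi_q=dF+\frac{a(F)}{(q\ell-\Psi)\,a'(F)}\,d\Psi=dF+O(\varepsilon).$$
At a good time we therefore have $|\xi_q(v_j)|\le C\varepsilon|v_{j+1}|\le CM^{-2+\eta}|v_j|$.

The vector $t_j$ is nearly parallel to $\partial_\psi$, because its $A$-component is at most $M^\eta|t_{j-1}|$. Since $F_\psi\ne0$ on $K$, the angle between $t_j$ and $v_j$ is bounded below. Hence $|v_j|\le C/|t_j|$, and $|R[\xi_q]-R_v|\le CM^{-2+\eta}|t_j|^{-2}$. At a matched pair this gives
$$P^2\,\big|R^+[\xi_{q_+}]-R^-[\xi_{q_-}]\big|\le CM^{-0.8+\eta}.\tag{9}$$

*Step 3: the third derivative of the slope.* Shift $s$ so that $s=0$ has the matched pair $(j,j')$, and consider either side. Choose constant unit covectors $\nu_l$ with $|\nu_l(t_l)|\ge|t_l|/2$, where $\nu_0$ is dual to $e$ and $\nu_j=d\psi$. Then $R[\nu_0]=0$.

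The difference $R[\nu_{l+1}]-R[\nu_l]$ is a determinant of size at most $CM^{1+c_l}$, divided by $\nu_l(t_l(s))\,\nu_{l+1}(t_{l+1}(s))$. By Lemma 4 and Cauchy's estimate, it is holomorphic on $|s|\le r_l/2$ and bounded there by $C|t_j|^{-2}M^{(2+3\eta)(j-l)}$.

Its third derivative on $|s|\le1/|t_j|$ is thus at most $C|t_j|M^{(3\eta-0.4)(j-l)}$. Summing over $l$ gives $R[d\psi]'''=o(|t_j|)$.

Let $b$ be the $\psi$-component of $t_j$, and let $\rho>0$ be small in terms of $K$ and $\bar W$. The same determinant formula gives
$$b^2\big(R[\xi_q]-R[d\psi]\big)=\pm f(A_j,\psi_j+bs)+o(1)\qquad(|bs|\le4\rho),$$
where $f$ belongs to the limiting passage. The sign is opposite on the two sides, because $x\mapsto x^*$ reverses orientation.

Put $h=Ps$ and $\beta_\pm=b_\pm/P$, and let $\Xi(h)=P^2(R^+[\xi_{q_+}]-R^-[\xi_{q_-}])$, with $P$ evaluated at $s=0$. On $|h|\le\rho$ we obtain $\Xi'''=\pm\Lambda+o(1)$, where
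$$\Lambda(h)=\beta_+f'''(A_+,\psi_++\beta_+h)+\beta_-f'''(A_-,\psi_-+\beta_-h).$$
In the limit, $\max|\beta_\pm|=1$, the plus point is simple, and the minus point lies in $K$.

We claim that $\Lambda\not\equiv0$. At regular points $f'''\not\equiv0$, so $\Lambda\equiv0$ would force both $\beta_\pm$ to be nonzero. By Lemma 2(i), $f'''$ at the minus point would then be a pure fourth-order pole. So $\mathcal W=0$ there, and that point is simple too. Matching the two poles gives $\beta_-=-\beta_+$ and $\psi_-=-\psi_+$. This is impossible, since both $\psi_\pm$ are negative.

By compactness and Hurwitz's theorem, all these functions $\Lambda$ have at most $Z$ zeros on $|h|\le\rho$, for some $Z=Z(K,\bar W)$.

*Step 4: exclusion.* Let $I\ni0$ be the dyadic interval with $\rho/(2P)<|I|\le\rho/P$, and divide it into $2^d$ equal parts. All points of $I$ share the itineraries of $s=0$ up to times $j,j'$ and have comparable $P$. Those for which $(j,j')$ is a matched pair satisfy (9), with $q_\pm\le e^{\bar W}$.

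For given $q_\pm$ and small $\varepsilon$, such points meet at most $2Z+8$ parts. Otherwise, along a sequence $\varepsilon\to0$, the function $\Xi$ would tend to zero at $Z+4$ uniformly separated points. Its quadratic Taylor part would be bounded, so a subsequence would converge. Rolle's theorem would then give $\Lambda$ at least $Z+1$ zeros.

These points therefore lie in parts filling a fraction at most $\chi=(2Z+8)e^{2\bar W}2^{-d}$ of $I$. Choose $d$ so that $\chi^{\kappa_0/6}\le1/8$, and replace $\chi$ by this upper bound.

Fix a pattern. Let $V_i$ be the union of the intervals $I$ belonging to the $i$th pair, over all points of the line with that pattern. At each point the next interval is shorter by a factor of at least $M/2$, so it lies within one part. Applying the preceding bound to the maximal intervals of $V_i$ gives $|V_{i+1}|\le\chi|V_i|$. Each pattern thus occupies length at most $C8^{-n}$. Summing over the patterns proves the lemma. ∎

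### D. Past and Future

Let $\delta>0$ be small compared with $\eta$. Say that $x$ has a *ray* of length $H$ if $g(0,l)\ge(1-\delta)l$ for all $1\le l\le H$. Put
$$\alpha_H=\Pr\{g(0,l)<(1-\delta/2)l\text{ for some }1\le l\le H\}.$$
Let $\mathcal F$ consist of the points of $G$ that have a ray of length $4/\delta$, have none of length $H$, and satisfy $\sum_{|i|\le l}c_i\le\delta l/2$ for all $l\ge1$.

**Lemma 7.** *For small $\varepsilon$ and all $H$, $\Pr(\mathcal F\cap\mathcal F^*)\le C\alpha_H^2$, where $C$ depends only on $G$.*

*Proof.* For $x\in\mathcal F$, let $k$ be the first time at which the ray fails. Then $(1-2\delta)l\le g(0,l)\le(1+\delta)l$ for $1\le l\le k$.

Let $v_l$ and $t_l$ be the images of $v=\hat s_{0,k}$ and of a perpendicular unit vector. Summing (7) shows that $|v_l|\le M^{-(1-C\delta)l}$, and that every $\hat s_{0,l}$ is within $o(1)$ of $\ker dF(x)$. Expanding in the basis $t_i,v_i$ gives
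$$\|J_{i,l}\|\le|v_i||t_l|+|t_i||v_l|\le2M^{-(1-C\delta)i}\|J_{0,l}\|\qquad(1\le i\le l\le k).\tag{10}$$

For $\rho\le2\rho_0$, let $\Sigma(x,\rho)$ be the set of $x'$ with the itinerary of $x$ up to time $k$ and with $|x_l'-x_l|\le\rho M^{-l/2}$ for $0\le l\le k$. We estimate its size, as in the volume lemma of [12], in terms of
$$w(x)=\min_{1\le l\le k}M^{-l/2}/\|J_{0,l}\|.$$

*Distortion.* For $x',x''\in\Sigma(x,\rho)$ we have $x'_l-x''_l=\tilde J_l(x'-x'')$, where $\tilde J_l$ is a product of derivatives averaged over segments. At a step $i\ge1$, the factor differs from $J_{i,i+1}$ by at most $M^{1+c_i-i/2}$. At step $0$, the factor $DS$ changes by $O(\rho_0)$. The factor $DL$ changes by $O(M^{1/2})$, since it depends only on the level, which $L$ preserves.

Telescope the product and use (10). By induction on $l$, step $i\ge1$ contributes at most $M^{-(1/2-C\delta)i}\|J_{0,l}\|$. Therefore
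$$\|\tilde J_l-J_{0,l}\|\le(C\rho_0+o(1))\|J_{0,l}\|.\tag{11}$$

Fix $\rho_0$ small. Then (11) has two consequences. First, $g(0,k)<(1-\delta/2)k$ throughout $\Sigma(x,\rho)$. Second, taking the $l$ that attains $w$, any two points of $\Sigma(x,\rho)$ satisfy $|\Delta B|\le Cw+|\Delta A|/10$. So $\Sigma(x,\rho)$ lies within $Cw$ of a graph $B=B(A)$ with Lipschitz constant $1/10$. Reversal exchanges $A$ and $B$, and hence
$$|\Sigma(x,2\rho_0)\cap\Sigma(x',2\rho_0)^*|\le Cw(x)w(x').\tag{12}$$

*Lower bound on the area.* Follow the orbit from $x_k^*$ to $x_0^*$, with the tangent vector corresponding to $v_k$. The bound on $|v_l|$ makes its final time hyperbolic. Lemma 4 then gives a curve through $x$ inside $\Sigma(x,\rho_0/2)$, of length at least $\rho_0/C$ and nearly tangent to $\ker dF$.

By (11) and continuity, transverse segments of length $\rho_0w/C$ issuing from this curve stay in $\Sigma(x,\rho_0)$. Thus $|\Sigma(x,\rho_0)|\ge w(x)/C$, with $C$ now depending on $\rho_0$.

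*Covering.* Select a maximal disjoint family of the sets $\Sigma(x,\rho_0)$, $x\in\mathcal F$, in order of increasing $k$. By the triangle inequality, the selected sets with $\rho_0$ doubled cover $\mathcal F$. By disjointness, their widths satisfy $\sum w\le C\alpha_H$. Summing (12) over pairs proves the lemma. ∎

### E. The Largest Lyapunov Exponent

We now prove the Proposition. Take $\theta$ from Lemma 6, an arbitrarily small $\delta\ll\theta$, and $\kappa\ll\delta$. Let $\mathcal G$ be the set of points with the following properties.

1. For all $l\ge1$, $\sum_{|i|\le l}c_i\le\kappa l$, and at most $\kappa l$ times in $[-l,l]$ are not tame.
2. For $l\ge n_1$, every subinterval of $[-l,l]$ of length at least $\kappa l$ spends a fraction at least $3\kappa_0$ of its time in $G$.
3. For $|l|\le n_1$, $g(0,l)\ge(1-\delta/10)|l|$. Also $|\hat s_{0,1}\wedge\hat s_{0,-1}|\ge M^{-\delta/10}$.
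4. For $l\ge n_1$ and $|i|\le l$, $x_i\notin X_{\lfloor l/40\rfloor}$.

Given $\gamma>0$, we can arrange that $\Pr(\mathcal G)>1-\gamma$. Choose $K$ and $\bar W$, then the block length of Lemma 5, then $n_1\gg1/\kappa$, and finally $\varepsilon$. Properties 1 and 2 follow from Lemmas 3 and 5 with the maximal ergodic inequality. Property 3 follows from (8), and property 4 from Lemma 6. The constants $C$ below do not depend on $\gamma$.

Call $x$ an *$H$-cut* if $x\in\mathcal G$ and $g(0,l)\ge0.9|l|$ for all $|l|\le H$. Let $\pi_H$ be the probability that $x$ is not an $H$-cut. Then $\pi_H\le\gamma$ for $H\le n_1$.

*Step 1: cuts produce growth.* At a cut, (7) keeps $\hat s_{0,\pm l}$ within $CM^{-1.5}$ of $\hat s_{0,\pm1}$ for $1\le l\le H$. By (6), splitting an interval at a cut loses at most $\delta/5$ in $g$. The growth between consecutive cuts is at least $1-\delta/10$. So if $k\le H$ and $[0,k]$ contains $b$ times that are not cuts, then
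$$g(0,k)\ge k-b-0.3\,\delta k.\tag{13}$$
The event defining $\alpha_H$ thus requires $b\ge\delta k/5$ for some $k\le H$. The maximal inequality gives $\alpha_H\le C\pi_H$.

Let $\mathcal B$ be the set of $x\in G$ such that neither $x$ nor $x^*$ has a ray of length $H$. By Lemma 7,
$$\Pr(\mathcal B)\le C\pi_H^2+2\gamma .$$

*Step 2: rays produce cuts.* Suppose that $x\in\mathcal G$ and that, for every $l\ge1$, at most $\kappa\kappa_0l$ times in $[-l,l]$ lie in $\mathcal B$. This fails with probability at most $\gamma+C\Pr(\mathcal B)$. We show that $x$ is an $(H+1)$-cut.

Suppose instead that $g(0,k)<0.9k$ for some $n_1<k\le H+1$. The interval $[-k,0]$ is treated in the same way. By property 2, every subinterval of length $\kappa k$ contains a time with a forward or a backward ray of length $H$. Consider these times in $(0,k)$.

If the first has a forward ray, or the last a backward ray, then $g(0,k)\ge k-O(\delta k)$, a contradiction. Otherwise some time $a$ with a backward ray is followed, within $O(\kappa k)$ steps, by a time with a forward ray. Hence
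$$g(0,a)\ge a-O(\delta k),\qquad g(a,k)\ge k-a-O(\delta k).$$

Put $n=\lfloor k/40\rfloor$. The triangle inequality and $g(0,k)<0.9k$ give $\min(a,k-a)\ge n$. Inequality (6) gives $|\hat s_{a,0}\wedge\hat s_{a,k}|\le M^{-2n}$.

For $v=\hat s_{a,k}$ we have
$$|J_{a,a+n}v|\le\|J_{a+n,k}\|/\|J_{a,k}\|\le M^{-n+O(\delta k)}.$$
The same estimate holds backward for $\hat s_{a,0}$. By the bound on the angle, it also holds backward for $v$. Together with properties 1 and 2, this puts $x_a$ in $X_n$, contradicting property 4.

*Step 3: induction.* We have shown that
$$\pi_{H+1}\le C(\pi_H^2+\gamma).$$
For $\gamma$ small, induction gives $\pi_H\le2C\gamma$ for every $H$. By (13), the mean of $g(0,H)/H$ is at least $1-4C\gamma-\delta$ for every $H$. It is at most $1+o(1)$ by Lemma 3. Kingman's subadditive theorem gives the same bounds for the mean exponent divided by $\ln M$. Since $\delta$ and then $\gamma$ are arbitrary, the Proposition follows. ∎

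## IV. RESULTS FOR THE PLASMA

### A. Three-Particle System

Up to isometries, the derivative of the flow is the product of the derivatives of the maps (2). These maps conserve $Q$ and commute with the common phase. The product is therefore block triangular, with two trivial one-dimensional blocks and the derivative of the reduced map. Its off-diagonal terms are log-integrable. So the largest exponent of the flow equals that of the reduced map divided by the mean time per step. Integrated against Liouville measure, it equals the exponent of the map integrated against the flux.

Use the coordinates $|w_1|^2$, $\arg(-\zeta/w_1)$ and the instantaneous phase of $w_1e^{-it}$, which moves at unit speed. Liouville measure is Lebesgue measure in these coordinates. Without collisions, its total would be $16\pi^2E$.

The configuration would then be uniform in a disk of radius $\sqrt{2E}$. The three collision walls lie at distance $1/\sqrt2$ from its center. At $E=1/3$ they leave the fraction $(2\pi+3\sqrt3)/(4\pi)$ of the disk. The volume of the energy surface thus tends to
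$$\tfrac{4\pi}3\,(2\pi+3\sqrt3).$$

There are six copies of $\mathcal X$, one for each ordered pair of bonds. Each carries flux $(2+o(1))\,\varepsilon^3|\mathcal X_0|$. By the Proposition, orbits through them contribute
$$(1+o(1))\,12\,\varepsilon^3\,\frac4{3\sqrt5}\,\ln\frac1\varepsilon$$
to the integral of $\lambda$.

Orbits that never have two active bonds contribute zero, as in Sec. II A. Orbits that remain in a lens forever contribute $O(\varepsilon^3)$, because $\int_D\ln\|D(\Gamma\sigma)\|$ is bounded. Dividing by the volume gives (1).

### B. $N$-Particle System

Choose $p$ disjoint triples of consecutive sheets, separated by at least one single sheet. This is possible since $N\ge4p$. The ring then consists of $N'=N-2p$ blocks. As long as no bond between blocks is active, the mean amplitude of each block is constant and the triples evolve independently.

Place the mean amplitudes, in order, at the vertices of a regular $N'$-gon of side $b$ in the complex plane. Translate the polygon so that $\sum z_j=0$. Its circumradius is at least $N'b/(2\pi)$, so it carries energy at least $N'^3b^2/(8\pi^2)$. By scaling, every energy in $(0,E-p/3]$ is realized with a side at most some fixed $b<1/3$.

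Within a triple, each amplitude differs from the mean by at most $\sqrt{4Q/3}$, which tends to $2/3$ as $Q\to1/3$. Thus, if all the internal energies $Q$ lie in a small interval $(1/3,1/3+\epsilon_1)$, every bond between blocks stays strictly inactive for all time. The same holds for all nearby choices of the mean amplitudes.

Shrink $\epsilon_1$ so that the Proposition applies and $p(1/3+\epsilon_1)<E$. For every $Q$ in the interval, a triple then has a positive exponent on a set of internal states of positive measure. For each such choice of internal states, an open set of mean amplitudes carries the remaining energy $E-\sum Q$. By Fubini's theorem these states have positive measure on the energy surface. The tangent dynamics splits into blocks, and each triple supplies one positive exponent. This proves (c).

## V. DISCUSSION AND CONCLUSIONS

Crossings alone do not make the periodic plasma chaotic. Chaos needs two adjacent bonds to be active, and it appears as soon as this is energetically possible. The threshold is $4/3$ of the crossing energy, for every $N\ge3$.

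In the normalization of [6], the minimum energy is $-2$ and crossings begin at $-3/2$. The exact threshold is then $-4/3$, compared with the value of about $-1.35$ read from the Poincaré plots there. The Proposition also shows that breathers of the kind reported in [7] are chaotic on a set of positive measure, at internal energies just above $1/3$.

The factors in (1) have a simple origin. The rate of passages through the lens scales as $\varepsilon^3$. Each passage is followed by a long shear that multiplies separations by about $1/\varepsilon$. Section III shows that folds and grazing collisions cancel only a vanishing fraction of this logarithmic growth.

Three limitations remain. The range of $\varepsilon$ in (b) is not explicit, because the proof uses compactness. For $N\ge4$ we prove that the chaotic set has positive measure, but not that it is large. Finally, the argument does not decide whether the high-energy plateau predicted in [1] survives in the thermodynamic limit.
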